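\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{mathrsfs}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{corr}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{conj}[equation]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\coker}{coker}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cc}{\mathscr{C}}
\newcommand{\LL}{\mathscr{L}}
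\newcommand{\MF}{\mathsf{MF}}
\newcommand{\sEnd}{\mathscr{E}\!nd}
\newcommand{\sHom}{\mathscr{H}\!om}
\newcommand{\ttor}{\mathscr{T}\!or}
\newcommand{\cat}{\mathscr{C}at}
\newcommand{\eps}{\varepsilon}
\newcommand{\red}{\mathrm{red}}
\newcommand{\vi}{$\mathsf{(i)}\;$}
\newcommand{\vii}{$\mathsf{(ii)}\;$}

\title{An obstruction to Kapustin--Rozansky categories\\ on Lagrangian intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Y,Z$ be smooth Lagrangian subvarieties of an algebraic symplectic manifold $X$. Kapustin and Rozansky predicted that the local categories of matrix factorizations attached to $Y\cap Z$ fit together into a global one, with Hochschild cohomology $\ttor^{\oo_X}_\bullet(\oo_Y,\oo_Z)$. We show that this is false, even when $Y$ and $Z$ have trivial canonical bundles and $Y\cap Z$ is projective. In our example no stack of categories on $Y\cap Z$, algebraic or analytic, is locally a category of matrix factorizations, whatever potentials and gluing functors are used.

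The obstruction is a Brauer class of order two, detected on the Wu manifold $SU(3)/SO(3)$. The example also shows that an orientation, which suffices to glue perverse sheaves of vanishing cycles, does not suffice to construct Donaldson--Thomas categories.
\end{abstract}

\section{Introduction}

\subsection{Main result}
We work over the complex numbers, in either the \'etale or the analytic topology.

Let $X$ be a smooth symplectic variety and $Y,Z\subset X$ smooth Lagrangian subvarieties. The scheme $W=Y\cap Z$ is locally the critical scheme $\Crit(f)$ of a function $f$ on a manifold $U$, see \cite{BF,BBJ}. Every such presentation provides a category of matrix factorizations. We ask whether these categories are the restrictions of a single stack on $W$.

Since the answer will be negative, we demand very little of that stack. By a \emph{chart} we mean a triple $(U,f,A)$. Here $U$ is a smooth variety, resp.\ a complex manifold, $f$ is a function on $U$ that vanishes at all its critical points, and $A$ is a finite dimensional algebra containing an idempotent $e$ with $eAe=\C$. The main case is $A=\C$; the reason for allowing other algebras is given in \S\ref{KRconj}. Matrix factorizations of $f$ with coefficients in $A$, with morphisms taken up to homotopy, form a stack $\MF(U,f,A)$ on $\Crit(f)$, see \S\ref{setup}.

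\begin{defn}\label{KRdef}
A \emph{Kapustin--Rozansky stack}, or \emph{KR stack}, on a scheme $W$ is a stack $\cc$ of $\C$-linear $\Z/2$-graded categories with the following property. Every point of $W$ has a neighborhood $W'$ for which there exist a chart $(U,f,A)$, an isomorphism $W'\cong\Crit(f)$ of schemes, resp.\ of analytic spaces, and an equivalence $\cc|_{W'}\simeq\MF(U,f,A)$.
\end{defn}

The definition imposes no condition on overlaps. The functions $f$ need not be related to a symplectic form, and $\cc$ is not required to be $\oo_W$-linear or to have a dg enhancement.

Our main result is the following.

\begin{thm}\label{main}
\vi There exist a smooth quasi-projective symplectic variety $X$ of dimension $18$ and smooth closed Lagrangian subvarieties $Y,Z\subset X$ such that the canonical bundles $K_Y$ and $K_Z$ are trivial, the scheme $Y\cap Z$ is projective, and $Y\cap Z$ carries no KR stack, either in the \'etale or in the analytic topology.

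\vii There exist a smooth affine symplectic variety $X$ and smooth closed Lagrangian subvarieties $Y,Z\subset X$ such that the tangent bundles of $X$, $Y$ and $Z$ are all trivial and $Y\cap Z$ carries no KR stack in the \'etale topology.

In both cases $X$ is covered by Zariski open sets, each of which is symplectomorphic to a cotangent bundle in such a way that $Y$ becomes the zero section and $Z$ becomes the graph of an exact $1$-form.
\end{thm}

The last assertion shows that the failure of the algebraic Darboux theorem, discussed in \cite[\S5.3]{BG}, plays no role here.

The derived intersection of $Y$ and $Z$ is $(-1)$-shifted symplectic \cite{PTVV}. An \emph{orientation} of such a derived scheme is a square root of the determinant of its cotangent complex.

\begin{corr}\label{DT}
There is an oriented $(-1)$-shifted symplectic derived scheme with projective truncation $W$ such that no sheaf of $2$-periodic dg categories on $W$, \'etale or analytic, is locally equivalent to the matrix factorizations of a critical chart of $W$. Moreover, $W$ is not the critical scheme of any holomorphic function on a complex manifold.
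\end{corr}

These results contrast with what is known one categorical level lower. Behrend and Fantechi \cite{BF} constructed a Gerstenhaber bracket on $\ttor^{\oo_X}_\bullet(\oo_Y,\oo_Z)$. Baranovsky and Ginzburg \cite{BG} constructed it for all pairs of smooth coisotropic subvarieties, together with Batalin--Vilkovisky operators depending on deformation data. Given an orientation, the perverse sheaves of vanishing cycles glue \cite{BBDJS,Bu}, and the resulting sheaf computes morphisms between quantized Lagrangians \cite{GS}. The bracket and the perverse sheaf therefore exist in both of our examples.

The closest earlier work is that of Hennion, Holstein and Robalo \cite{HHR}, which addresses conjectures of Kontsevich--Soibelman and Toda on Donaldson--Thomas categories; see also \cite{To}, and \cite{Yi} for a recent account of the Lagrangian case. They glue matrix factorizations \emph{up to isotopy}, given an orientation and a trivialization of one further class $\beta_3\in H^3(W,\Z/2)$. So a datum of spin type was already known to enter the problem. That class, however, obstructs one particular gluing procedure, based on Kn\"orrer periodicity, and leaves open whether another procedure could succeed. To our knowledge, Theorem \ref{main} gives the first oriented examples in which no gluing exists.

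\subsection{Construction of the obstruction}\label{obstr}
Let $\Sym_n$ be the space of symmetric $n\times n$ matrices, and let $W_0$ be the critical scheme of the function $(b,y)\mapsto y^tby$ on $\Sym_3\times\C^3$. Its equations are $y_iy_j=0$ and $by=0$. Hence
\begin{equation}\label{W0}
\oo_{W_0}=\oo_{\Sym_3}\oplus\coker(b),
\end{equation}
where the second summand is an ideal of square zero. The smooth locus of $W_0$ is $\{\det b\neq0\}$.

We call a point $w$ of a scheme $W$ a \emph{Wu point} if the analytic germ $(W,w)$ is isomorphic to $(W_0\times\C^l,0)$ for some $l\ge0$. The smooth points of $W$ close to $w$ then lie in a single connected component of the smooth locus of $W$. We say that this component is \emph{adjacent} to $w$.

\begin{thm}\label{crit}
Let $W$ be a separated scheme of finite type with a Wu point $w$, and let $S$ be the component of the smooth locus adjacent to $w$.

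\vi If $\pi_2(S)=0$, then $W$ has no KR stack in the \'etale topology.

\vii If $\pi_2(S)=0$ and $\pi_3(S)$ is finite, then $W$ has no KR stack in the analytic topology.
\end{thm}

To prove this, we consider those objects of a KR stack over $S$ whose endomorphism sheaf is as small as possible. They form a $\Gm$-gerbe over a covering space of $S$. This gerbe depends only on the stack, and it gives a class in $H^3(\widetilde S,\Z)$, where $\widetilde S$ is the universal cover. Next, every neighborhood of $w$ contains a copy of the Wu manifold
\[
M=SU(3)/SO(3)
\]
lying in $S$. In any chart at $w$ our class restricts to a nonzero element of $H^3(M,\Z)$, because the nilradical of $\oo_W$ retains enough information about the Hessian of $f$. The hypotheses of Theorem \ref{crit} say that $\widetilde S$ has no such class.

The local ingredients have precedents. The relation between Morse--Bott matrix factorizations and the Clifford algebra of the normal bundle is discussed in \cite{KRS,KR} and made precise by Teleman \cite{Te}. Addington, Segal and Sharpe \cite{ASS} recover double covers and $B$-fields from matrix factorizations of families of quadrics. The topological Brauer class of a Clifford bundle was computed by Donovan and Karoubi \cite{DK}. We prove below the versions of these facts that we use.

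\subsection*{Notation.}
Points of schemes are closed points. The words ``neighborhood'' and ``locally'' refer to the topology under discussion. Thus the local ring at a point is the henselian local ring, resp.\ the ring of holomorphic germs. Homotopy groups and integral cohomology always refer to the classical topology. In a $\Z/2$-graded category the morphism spaces are $\Z/2$-graded, and isomorphisms are understood to be even.

\subsection{The conjecture of Kapustin and Rozansky}\label{KRconj}
The following prediction comes from Rozansky--Witten theory \cite{KRS,KR}. We take its formulation from \cite[\S1.3]{BG}.

\begin{conj}\label{conj}
Every pair of smooth Lagrangians $Y,Z\subset X$ determines a triangulated category $\cat_X(Y,Z)$ whose Hochschild cohomology is the Gerstenhaber algebra $\ttor^{\oo_X}_\bullet(\oo_Y,\oo_Z)$. If $Y$ is the zero section of a cotangent bundle and $Z$ is the graph of $df$, this is the category of matrix factorizations of $f$.
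\end{conj}

We read the conjecture as a statement that is local on $Y\cap Z$. Indeed, the Tor algebra is a sheaf, and in \cite{KR} the general case is to be assembled from cotangent charts. With this reading, the conjecture provides a KR stack, so \emph{Theorem \ref{main} disproves it}. It remains false if one requires the Lagrangians to be spin or Calabi--Yau.

Definition \ref{KRdef} also excludes two natural ways of changing the local models while keeping the Hochschild cohomology. First, one may try other potentials. The Hochschild cohomology of matrix factorizations of $f$ is the Koszul homology of $df$ \cite{LP,Pr}, whose part of degree zero is $\oo_{\Crit(f)}$. So the condition $W'\cong\Crit(f)$ is just the part of degree zero of the conjectured isomorphism. Second, one may tensor the local categories with an algebra $A$ such that $HH^\bullet(A)=\C$, for instance the path algebra of a tree. This is why we allow coefficients.

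We make no claim about abstract categories, unrelated to matrix factorizations, whose Hochschild cohomology might happen to be isomorphic to the Tor algebra.

\section{Line objects and their gerbes}

\subsection{Algebraic setup}\label{setup}
Let $(U,f,A)$ be a chart. A \emph{factorization} is a $\Z/2$-graded right $\oo_U\otimes A$-module $E$, locally a direct summand of a free module of finite rank, with an odd endomorphism $d$ such that $d^2=f$. For two factorizations, $\sHom_{\oo_U\otimes A}(E,E')$ is a $\Z/2$-graded complex of vector bundles. We denote its cohomology sheaves by $\sHom^0(E,E')$ and $\sHom^1(E,E')$, and we write $\sEnd^i(E)=\sHom^i(E,E)$.

Locally $E$ has an $A$-linear connection $\nabla$. For a vector field $v$ put $\partial_vd=[\nabla_v,d]$. Then
\begin{equation}\label{dd}
d\circ\partial_vd+\partial_vd\circ d=v(f).
\end{equation}
Hence the sheaves $\sHom^i(E,E')$ are coherent $\oo_{\Crit(f)}$-modules. Factorizations, with these sheaves as morphisms, form a prestack on $U$. We let $\MF(U,f,A)$ be the restriction to $\Crit(f)$ of the associated stack. Its stalk at a point is the homotopy category of factorizations over the local ring of $U$.

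\begin{rem}\label{dg}
A sheaf of $2$-periodic dg categories that is locally equivalent to matrix factorizations gives a KR stack: take graded homotopy categories and pass to the associated stack. It makes no difference whether the local models are idempotent completed. Indeed, idempotents lift along surjections of finite algebras over a henselian local ring, so the stalks of $\MF(U,f,A)$ are already idempotent complete.
\end{rem}

Suppose that the scheme $S=\Crit(f)$ is smooth, of codimension $k$ and with ideal $J$. Both $f$ and $df$ vanish along $S$, so $f\in J^2$. Locally, write $f=\sum a_{ij}z_iz_j$, where $z_1,\dots,z_k$ generate $J$ and $a$ is symmetric. The derivatives of $f$ generate $J$, so $a$ is invertible along $S$. After extracting square roots we obtain generators $y_1,\dots,y_k$ of $J$ with
\[
f=y_1^2+\dots+y_k^2 .
\]
We call such generators \emph{Morse coordinates}. They exist locally in both topologies.

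\subsection{Rigidity of line objects}
Let $\cc$ be a KR stack on a smooth variety, resp.\ a complex manifold, $S$.

\begin{defn}
A \emph{line object of type $0$} is a local section $E$ of $\cc$ such that $\sEnd^0(E)\cong\oo_S$ as sheaves of $\C$-algebras and $\sEnd^1(E)=0$. A \emph{line object of type $1$} is a pair $(E,\gamma)$, where $\sEnd^0(E)\cong\oo_S$ and $\gamma$ is a section of $\sEnd^1(E)$ with $\gamma^2=1$. Isomorphisms of line objects of type $1$ must intertwine the elements $\gamma$.
\end{defn}

This definition does not refer to charts. To work with it, observe that the only endomorphism $\alpha$ of the sheaf of $\C$-algebras $\oo_S$ is the identity. Indeed, suppose that $c=\alpha(g)(x)$ differs from $g(x)$. Then $g-c$ is invertible near $x$ and $\alpha(g-c)$ is not, which is absurd.

It follows that the isomorphism $\sEnd^0(E)\cong\oo_S$ is unique. In any chart it is inverse to the map $\oo_S\to\sEnd^0(E)$ given by scalar multiplication. In type $1$ we conclude that $\gamma$ commutes with $\sEnd^0(E)$ and that $\sEnd^1(E)$ is the free $\oo_S$-module generated by $\gamma$. In both types, the automorphism sheaf of a line object is canonically $\Gm=\oo_S^*$.

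Fix $\eps\in\{0,1\}$. Let $\LL$ be the stack in groupoids of line objects of type $\eps$, and let $\Pi$ be the sheaf of their isomorphism classes.

\begin{prop}\label{rigid}
The sheaf $\Pi$ is locally constant.
\end{prop}

\begin{proof}
We may assume that $\cc=\MF(U,f,A)$ and that Morse coordinates define a smooth map $y:U\to\C^k$ with $S=y^{-1}(0)$. Let $R$ be the local ring of $\C^k$ at $0$. Let $\Lambda$ be the set of isomorphism classes of line objects of type $\eps$ for the function $\sum y_i^2$ over $R$; here the critical scheme is a point. Since $y$ is flat, the pullback $y^*P$ of such an object $P$ is a line object on $S$. This gives a map from the constant sheaf with fiber $\Lambda$ to $\Pi$. We show that it is bijective on the stalk at each point $x\in S$.

Let $T$ be the local ring of $U$ at $x$. Choose $t=(t_1,\dots,t_m)$ so that $(t,y)$ is a regular system of parameters of $T$. Then $R\to T/(t)$ is an isomorphism. Let $E$ be a line object over $T$ and put $E_0=E/tE$. The sequence $t$ is regular on the terms of the complex $\End(E)$. It is also regular on its cohomology, which is free over $T/(y)$. Therefore
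\[
H^\bullet(\End E_0)=H^\bullet(\End E)\otimes_TT/(t),
\]
and $E_0$ is a line object over $R$. Since $(y^*P)_0=P$, our map is injective on the stalk. For surjectivity we must show that $E$ is isomorphic to $E'=y^*E_0$.

Put $C_j=\Hom(E',E)\otimes_TT/(t_1,\dots,t_j)$ for $0\le j\le m$, so that $C_m=\End(E_0)$. If $\eps=0$, let $H^\bullet_j$ be the cohomology of $C_j$. If $\eps=1$, choose closed representatives $\gamma,\gamma'$ of the given odd endomorphisms of $E,E'$. The map
\[
\iota(\phi)=(-1)^{\deg\phi}\,\gamma\,\phi\,\gamma'
\]
is a $T$-linear chain map of each $C_j$, and it induces an involution on cohomology. In this case let $H^\bullet_j$ be the $\iota$-invariant part of the cohomology. In $H^\bullet(C_m)=\C\oplus\C\gamma$ we have $\iota(1)=1$ and $\iota(\gamma)=-\gamma$. So in both cases $H^0_m=\C\cdot1$ and $H^1_m=0$, and there are exact sequences of finitely generated $T$-modules
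\[
H^0_{j-1}\longrightarrow H^0_j\longrightarrow H^1_{j-1}\xrightarrow{\ t_j\ }H^1_{j-1}\longrightarrow H^1_j .
\]
If $H^1_j=0$, then $H^1_{j-1}=0$ by Nakayama's lemma, and so $H^0_{j-1}\to H^0_j$ is onto. By descending induction, the identity of $E_0$ lifts to an even morphism $\phi:E'\to E$, which intertwines $\gamma'$ and $\gamma$ if $\eps=1$. In the same way it lifts to $\psi:E\to E'$. The composites $\phi\psi$ and $\psi\phi$ are elements of the local ring $T/(y)$ with residue $1$. Hence $\phi$ is an isomorphism.
\end{proof}

Thus $\Pi$ is a covering space of $S$, possibly empty, and $\LL$ is a $\Gm$-gerbe over $\Pi$. In the \'etale topology, a locally constant sheaf of sets on a normal variety is a disjoint union of finite \'etale covers \cite[Exp.~X, 5.14]{SGA3}. So in that case every connected component of $\Pi$ is a smooth variety.

The gerbe has a class in $H^2(\Pi,\Gm)$. Passing to the analytic topology if necessary, and using the exponential sequence, we obtain a class
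\[
\tau\in H^3(\Pi,\Z).
\]
The formation of $\Pi$ and $\tau$ commutes with restriction to neighborhoods and with equivalences of stacks.

\subsection{Standard objects}\label{standard}
Let $(U,f,A)$ be a chart with $S=\Crit(f)$ smooth of codimension $k$, and take $\eps\equiv k \bmod 2$. The class of $f$ in $J^2/J^3$ is a nondegenerate quadratic form on the normal bundle $N$ of $S$ in $U$. Give $\oo_S^{\,\eps}$ the unit form. The bundle $N\oplus\oo_S^{\,\eps}$ has even rank, so its Clifford algebra, with the grading forgotten, is an Azumaya algebra.

Let $\Cl_{k+\eps}$ be the algebra with anticommuting odd generators $e_1,\dots,e_{k+\eps}$ of square $1$. Let $\Delta$ be one of its two irreducible graded modules, so that $\Cl_{k+\eps}=\End_\C(\Delta)$. Given Morse coordinates $y$, put
\[
K(y,\Delta)=\Big(\oo_U\otimes\Delta\otimes eA,\quad d=\sum_{i=1}^ky_ie_i\Big),
\]
and put $\gamma=e_{k+1}$ if $\eps=1$. Since $\End_A(eA)=eAe=\C$, the endomorphism complex is $\oo_U\otimes\Cl_{k+\eps}$. Identify $\Cl_{k+\eps}$ with the exterior algebra on the $e_i$. Then the supercommutator with $d$ is twice the Koszul differential of $y_1,\dots,y_k$. Its cohomology is $\oo_S$ if $\eps=0$, and $\oo_S\oplus\oo_S\gamma$ if $\eps=1$. So $K(y,\Delta)$ is a line object of type $\eps$.

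Call a line object \emph{standard} if it is locally isomorphic to some $K(y,\Delta)$. The classes of standard objects form a subsheaf $\Pi^{\mathrm{st}}\subset\Pi$ with nonempty stalks.

\begin{prop}\label{cliff}
\vi The subsheaf $\Pi^{\mathrm{st}}$ is locally constant.

\vii Over $\Pi^{\mathrm{st}}$, the class of the gerbe $\LL$ is the pullback of the Brauer class of $\Cl(N\oplus\oo_S^{\,\eps})$.
\end{prop}

\begin{proof}
We keep the notation of the proof of Proposition \ref{rigid}. Suppose that $y^*P$ is isomorphic to $K(y',\Delta)$ near one point $x$. Reducing modulo $t$, we get $P\cong K(y'_0,\Delta)$, where the images $y'_0$ of $y'$ in $R$ are Morse coordinates for $\sum y_i^2$. Then $y^*P\cong K(y'_0\circ y,\Delta)$ is standard at all points of $S$. This proves (i).

For a factorization $E$, the restriction $Ee|_S$ is a $\Z/2$-graded complex. Let $F(E)$ be its cohomology sheaf. By \eqref{dd}, the operators $\partial_vd$ act on $F(E)$. A change of connection alters $\partial_vd$ by a commutator with $d$, so this action is independent of $\nabla$. Differentiating the equation $d'\phi=(-1)^{\deg\phi}\phi\, d$ shows that closed morphisms $\phi$ supercommute with the action. Null-homotopic morphisms induce zero on $F$. Thus $F$ is a functor from $\MF(U,f,A)$ to graded $\oo_S$-modules equipped with an $\oo_S$-linear action of $T_U|_S$ by odd operators.

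For $E=K(y,\Delta)$ we have $F(E)=\oo_S\otimes\Delta$, and $v$ acts by $\sum v(y_i)e_i$. Hence for every standard object the sheaf $F(E)$ is a vector bundle and the action factors through $N$. Together with $F(\gamma)$ when $\eps=1$, it defines an isomorphism
\[
\Cl(N\oplus\oo_S^{\,\eps})\xrightarrow{\ \sim\ }\sEnd_{\oo_S}(F(E)).
\]
So $F$ is a morphism from $\LL|_{\Pi^{\mathrm{st}}}$ to the gerbe of splittings of the pulled back Azumaya algebra. It is the identity on the automorphism groups $\Gm$, and is therefore an equivalence of gerbes.
\end{proof}

\begin{corr}\label{w3}
Let $j:M'\to\Pi^{\mathrm{st}}$ be a continuous map from a compact manifold. Assume that the quadratic bundle $j^*N$ is the complexification of an oriented Euclidean bundle $N_{\mathbb R}$. Then $j^*\tau$ is the image of $w_2(N_{\mathbb R})$ under the Bockstein map $H^2(M',\Z/2)\to H^3(M',\Z)$.
\end{corr}

\begin{proof}
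The pullback of the Clifford bundle is associated with the frame bundle of $N_{\mathbb R}\oplus\mathbb R^\eps$ through the homomorphism $SO(k+\eps)\to PGL(\Delta)$. This homomorphism is covered by the spin representation, which sends $-1\in\mathrm{Spin}(k+\eps)$ to $-1$. Hence the obstruction to lifting the structure group from $PGL(\Delta)$ to $GL(\Delta)$ is the image of $w_2$ under the inclusion of $\{\pm1\}$ into the sheaf of continuous $\C^*$-valued functions. The exponential sequence identifies the induced map on $H^2$ with the Bockstein map.
\end{proof}

\section{Intersections defined by families of quadratic forms}

\subsection{The Hessian near a Wu point}
Let $f$ be a holomorphic function on a complex manifold $U$ that vanishes at all points of $W=\Crit(f)$. Assume that $B=W_\red$ is smooth, with ideal $J\subset\oo_U$. As before, $f\in J^2$, so $f$ defines a quadratic form $h$ on the normal bundle $N$ of $B$ in $U$. This form may now degenerate.

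If $f=\sum a_{ij}z_iz_j$ as in \S\ref{setup}, then $h=a|_B$. Modulo $J^2$, the Jacobian ideal of $f$ is generated by the elements $\sum_ja_{ij}z_j$. Writing $\mathcal N$ for the nilradical of $\oo_W$, we obtain
\begin{equation}\label{coker}
\coker(h:N\to N^\vee)\cong\mathcal N/\mathcal N^2 .
\end{equation}
The right hand side depends only on $W$.

\begin{lemma}\label{wu}
Let $w\in W$ be a Wu point. There is a continuous map $i$ from $M=SU(3)/SO(3)$ to the smooth locus of $W$, with image in any prescribed neighborhood of $w$, such that $i^*(N,h)$ is the complexification of an oriented Euclidean bundle whose class $w_2$ has nonzero Bockstein in $H^3(M,\Z)$.
\end{lemma}

\begin{proof}
By \eqref{W0} and \eqref{coker}, near $w$ we have $\coker(h)\cong\coker(b)$. Here $b$ is a symmetric $3\times3$ matrix whose six entries are part of a coordinate system on $B$ centered at $w$. In particular $h$ has corank $3$ at $w$. After shrinking $B$, we can write $h$ as the orthogonal sum of a unit form and a form $h':B\to\Sym_3$ with $h'(w)=0$.

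The modules $\coker(h')$ and $\coker(b)$ have the same Fitting ideals. So the entries of $h'$ generate the same ideal as those of $b$. The differentials of the six entries of $h'$ therefore span a space of dimension six at $w$, which means that $h'$ is a submersion there. Choose a local section $s$ of $h'$ with $s(0)=w$. For small $\delta>0$ put
\[
i(g\cdot SO(3))=s(\delta^2\,gg^t),\qquad g\in SU(3).
\]
The image lies in $\{\det h'\neq0\}$, which is the smooth locus of $W$ near $w$.

The columns of $\delta^{-1}(g^t)^{-1}$ are an orthonormal basis for the form $\delta^2gg^t$, and this basis depends $SO(3)$-equivariantly on $g$. Hence, up to a trivial summand, $i^*(N,h)$ is the complexification of the Euclidean bundle with frame bundle $SU(3)\to M$. A spin structure on that bundle would be a double cover of $SU(3)$ that is nontrivial on each fiber. Since $SU(3)$ is simply connected, $w_2\neq0$.

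Finally, the homotopy sequence gives $\pi_1(M)=0$ and $\pi_2(M)=\Z/2$. Thus $H^2(M,\Z)=0$, and the Bockstein map is injective on $H^2(M,\Z/2)$.
\end{proof}

\subsection{Lagrangians from Lagrangian subbundles}\label{subb}
Let $V=\C^{2n}$, with coordinates $(y,p)$ and symplectic form $\sum dp_i\wedge dy_i$. The primitive
\[
\theta=\tfrac12\sum_i(p_i\,dy_i-y_i\,dp_i)
\]
is invariant under $Sp(V)$ and vanishes on every Lagrangian vector subspace. Let $G$ be the Lagrangian Grassmannian of $V$. For a smooth variety $B$ put
\[
X=T^\vee B\times V,
\]
with symplectic form $d(\lambda+\theta)$, where $\lambda$ is the Liouville form of $T^\vee B$.

A morphism $B\to G$ is the same as a Lagrangian subbundle $L\subset B\times V$. The restriction of $\theta$ to the total space $\Tot(L)$ vanishes along the fibers. Its value at $(b,v)$ is therefore the pullback of a covector $\theta_{b,v}\in T_b^\vee B$. The map
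\[
\Tot(L)\to X,\qquad (b,v)\mapsto(b,-\theta_{b,v},v),
\]
is a closed embedding, and $\lambda+\theta$ vanishes on its image. The image has dimension $\frac12\dim X$, so it is Lagrangian.

Now let $\varphi=(\varphi_1,\varphi_2):B\to G\times G$ be a morphism, with corresponding subbundles $L_1,L_2$. Let $Y\cong\Tot(L_1)$ and $Z\cong\Tot(L_2)$ be the resulting Lagrangians, and put $W=Y\cap Z$. Both Lagrangians contain the zero section $B\subset X$. The variety $G\times G$ is the union of the smooth strata
\[
\Sigma_r=\{(L,L'):\ \dim L\cap L'=r\},\qquad 0\le r\le n .
\]

\begin{lemma}\label{inter}
\vi Every point of $B$ has a Zariski open neighborhood $B'$ over which $X$ is symplectomorphic to $T^\vee(B'\times\C^n)$, in such a way that $Y$ is the zero section and $Z$ is the graph of the differential of $\frac12y^tq(b)y$, for a morphism $q:B'\to\Sym_n$.

\vii Assume that $\varphi$ is transversal to all the strata $\Sigma_r$. Then $W_\red=B$, and the smooth locus of $W$ is $\varphi^{-1}(\Sigma_0)$. If $n=3$, every point of $\varphi^{-1}(\Sigma_3)$ is a Wu point.
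\end{lemma}

\begin{proof}
Given a point of $B$, choose a Lagrangian subspace of $V$ transversal to both $L_1$ and $L_2$ at that point. After a linear symplectic change of coordinates it is $\{y=0\}$. Over the open set $B'$ where transversality persists, $L_a=\{p=q_a(b)y\}$ with $q_a$ symmetric, for $a=1,2$. On $\Tot(L_a)$ we have $\theta=-\frac12y^t(dq_a)y$. So the corresponding Lagrangian in $T^\vee B'\times V=T^\vee(B'\times\C^n)$ is the graph of $df_a$, where $f_a=\frac12y^tq_ay$. Translation by $-df_1$ gives (i), with $q=q_2-q_1$.

In this chart $W\subset B'\times\C^n$ is defined by the equations
\[
q(b)y=0,\qquad y^t(\partial_vq)\,y=0\quad\text{for all vector fields $v$ on $B'$}.
\]
The stratum $\Sigma_r$ is the locus where $q_2-q_1$ has corank $r$. Its normal space is the space of quadratic forms on the kernel. Transversality thus says that every quadratic form on $\ker q(b)$ is the restriction of some $\partial_vq$. This forces $y=0$ at all points of $W$, so $W_\red=B$. The Zariski tangent space of $W$ at $b$ is $T_bB\oplus\ker q(b)$. Hence $W$ is smooth at $b$ exactly when $q(b)$ is invertible. Finally, if $n=3$ and $q(b)=0$, then $q$ is a submersion at $b$, and the germ $(W,b)$ is the product of $(W_0,0)$ with a smooth germ.
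\end{proof}

\section{Proofs of main results}

\subsection{Proof of Theorem \ref{crit}}
Suppose that $\cc$ is a KR stack on $W$. Choose a neighborhood $W'\cong\Crit(f)$ of $w$ on which $\cc\simeq\MF(U,f,A)$. In both topologies, $W'\to W$ is a local isomorphism of analytic spaces. Shrinking $U$, we may assume that $W'_\red$ is smooth and connected, of some codimension $k$. The smooth locus $S'$ of $W'$ is then connected, and it maps to $S$.

Take $\eps\equiv k\bmod 2$, and let $\Pi\to S$ and $\tau$ be constructed from $\cc|_S$. The pullback of $\Pi$ to $S'$ contains the nonempty covering $\Pi^{\mathrm{st}}$ of Proposition \ref{cliff}. Let $i:M\to S'$ be the map of Lemma \ref{wu}. Since $M$ is simply connected, $i$ lifts to $\Pi^{\mathrm{st}}$. Projecting to $\Pi$, we get a map $j:M\to\Pi_0$ to a connected component $\Pi_0$ of $\Pi$. By Corollary \ref{w3} and Lemma \ref{wu},
\[
j^*\tau\neq0 .
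\]
The universal cover $\widetilde S$ of $S$ is also the universal cover of $\Pi_0$, and $j$ lifts to it. So the pullback $\widetilde\tau\in H^3(\widetilde S,\Z)$ of $\tau|_{\Pi_0}$ is nonzero.

Assume now that $\pi_2(S)=0$. The Hurewicz and universal coefficient theorems give
\[
H^3(\widetilde S,\Z)=\Hom(\pi_3(S),\Z).
\]
If $\pi_3(S)$ is finite, this group vanishes, and we obtain (ii). In any case the group is torsion free. In the \'etale topology $\Pi_0$ is a smooth variety, so $H^2_{\text{\'et}}(\Pi_0,\Gm)$ is a torsion group \cite[Proposition 1.4]{Gr}. Then $\widetilde\tau$ is torsion, hence zero. This contradiction proves (i). \qed

\subsection{Proof of Theorem \ref{main}(i): a Fano sixfold}\label{fano}
We use the following Lefschetz theorem of Goresky and MacPherson \cite[Part II, \S1.2]{GM}.

\begin{thm}\label{lef}
Let $O$ be a smooth connected variety and $\psi:O\to\PP^r$ a morphism with finite fibers, not necessarily proper. For a general linear subspace $H\subset\PP^r$ of codimension $c$, the map $\pi_i(\psi^{-1}(H))\to\pi_i(O)$ is bijective for $i<\dim O-c$.
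\end{thm}

Take $n=3$ in \S\ref{subb}. Then $G$ has dimension $6$. Its Pl\"ucker embedding spans a $\PP^{13}$, the tautological bundle has determinant $\oo(-1)$, and $K_G=\oo(-4)$. Let $\widehat G\subset\C^{14}\subset\Lambda^3V$ be the affine cone over $G$ with the vertex removed. Put
\[
Q=(\widehat G\times\widehat G)/\Gm\ \subset\ \PP^{27},
\]
where $\Gm$ acts by simultaneous scaling. This is a smooth variety of dimension $13$. Its closure is the join of two copies of $G$, and the complement of $Q$ in the join consists of those two copies. The projection $Q\to G\times G$ is a principal $\Gm$-bundle, on which both $\oo(1,0)$ and $\oo(0,1)$ pull back to $\oo_Q(1)$. Therefore $K_Q=\oo_Q(-8)$.

Let $H\subset\PP^{27}$ be a general linear subspace of codimension $7$, and put
\[
B=Q\cap H .
\]
Since $7>\dim G$, the subspace $H$ misses both copies of $G$. So $B$ is projective. By Bertini's theorem it is smooth of dimension $6$, and by adjunction $K_B=\oo_B(-1)$.

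Let $\varphi:B\to G\times G$ be the projection, and construct $X,Y,Z$ as in \S\ref{subb}. Then $\dim X=18$. The canonical bundle of $\Tot(L_a)$ is the pullback of
\[
K_B\otimes(\det L_a)^{-1}=\oo_B(-1)\otimes\oo_B(1).
\]
Thus $K_Y$ and $K_Z$ are trivial.

The preimages in $Q$ of the strata $\Sigma_r$ are smooth, and a general $H$ is transversal to each of them. Hence $\varphi$ is transversal to all $\Sigma_r$. By Lemma \ref{inter}, $W=Y\cap Z$ is a closed subscheme of $\Tot(L_1)$ supported on the zero section. So it is finite over $B$, and therefore projective. The preimage in $Q$ of the diagonal $\Sigma_3$ is a locally closed subvariety of $\PP^{27}$ of dimension $7$. It meets $H$, so $W$ has a Wu point.

It remains to study the smooth locus $S=\varphi^{-1}(\Sigma_0)$. Identify $\Lambda^6V$ with $\C$. Two Lagrangian subspaces with Pl\"ucker vectors $x,x'$ are transversal if and only if $x\wedge x'\neq0$. Consider
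\[
O=\{(x,x')\in\widehat G\times\widehat G:\ x\wedge x'=1\}.
\]
The natural map $\psi:O\to\PP^{27}$ is an \'etale double cover of the part of $Q$ that lies over $\Sigma_0$. Hence $\psi^{-1}(H)$ is a double cover of $S$.

The group $Sp_6$ acts transitively on pairs of transversal Lagrangian subspaces. The stabilizer of a pair is $GL_3$, and it acts on $(x,x')$ through the characters $(\det,\det^{-1})$. It follows that
\[
O\cong Sp_6/SL_3 .
\]
Both groups are $2$-connected and have $\pi_3=\Z$. The composite $SL_3\to Sp_6\to SL_6$ is the sum of the standard representation and its dual, so it induces multiplication by $2$ on $\pi_3$. In particular $\pi_3(SL_3)\to\pi_3(Sp_6)$ is nonzero. By the homotopy sequence, $O$ is $2$-connected and $\pi_3(O)$ is finite.

Since $\dim O-7=6$, Theorem \ref{lef} shows that $\psi^{-1}(H)$ has the same properties. So $S$ is connected, $\pi_2(S)=0$, and $\pi_3(S)$ is finite. By Theorem \ref{crit}, there is no KR stack on $W$ in either topology. The assertion about cotangent charts is Lemma \ref{inter}(i). \qed

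\subsection{Proof of Theorem \ref{main}(ii): the symplectic group}
Take $n=3$ and $B=Sp_6$. Fix a Lagrangian subspace $L\subset V$ and put $\varphi(g)=(L,gL)$. The bundles $L_1$ and $L_2$ are trivial. Thus $Y\cong Z\cong Sp_6\times\C^3$ and $X=T^\vee Sp_6\times\C^6$ are affine varieties with trivial tangent bundles.

The map $\varphi_2$ is a surjective submersion, and each $\Sigma_r$ is an $Sp_6$-orbit, so it submerses onto the first factor $G$. Hence $\varphi$ is transversal to all $\Sigma_r$ and meets $\Sigma_3$. By Lemma \ref{inter}, the scheme $W$ has a Wu point, and its smooth locus is
\[
S=\{g\in Sp_6:\ gL\cap L=0\}.
\]
This is a fiber bundle over the affine space of Lagrangian complements to $L$. The fiber is the stabilizer of $L$, which is homotopy equivalent to $GL_3$. Hence $S$ is connected and $\pi_2(S)=0$, and Theorem \ref{crit}(i) applies. The cotangent charts are again given by Lemma \ref{inter}(i). \qed

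\begin{rem}
Here $\pi_3(S)=\Z$, so the argument does not exclude an analytic KR stack. It shows that the class $\tau$ of such a stack would have infinite order.
\end{rem}

\subsection{Proof of Corollary \ref{DT}}
Take the derived intersection of the Lagrangians of \S\ref{fano}. The determinant of its cotangent complex is the restriction of $K_Y\otimes K_Z\otimes K_X^{-1}$. This is trivial, so there is an orientation. The first assertion now follows from Theorem \ref{main}(i) and Remark \ref{dg}.

Suppose that $W\cong\Crit(f)$ for a holomorphic function $f$ on a complex manifold $U$. Then $f$ is constant on the connected manifold $W_\red$, and we may assume that it vanishes there. In that case $\MF(U,f,\C)$ is an analytic KR stack on $W$, which is impossible. \qed

\section{Examples}

\subsection{A line with an embedded point}
If no orientation is required, Conjecture \ref{conj} already fails for $\dim X=4$. The covering $\Pi$ detects this without the gerbe. The scheme that appears is the non-orientable d-critical locus found by Joyce \cite{Jo}.

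In \S\ref{subb} take $n=1$ and $B=G=\PP^1$, with $\varphi_1$ constant and $\varphi_2$ the identity. Then $W$ is $\PP^1$ with one embedded point $w$, near which it is $\Crit(zy^2)$. Its smooth locus is $S=\PP^1\smallsetminus\{w\}$.

\begin{prop}
The scheme $W$ has no KR stack in either topology.
\end{prop}

\begin{proof}
Suppose that there is one. Choose a chart at $w$, and define $k$, $\eps$ and $\Pi$ as in the proof of Theorem \ref{crit}. By \eqref{coker}, $\det h$ has a simple zero at $w$. So the two orientations of the quadratic bundle $N$ are exchanged along a small loop around $w$.

On the other hand, a standard object $E$ determines an orientation of $N$. Indeed, let $v_1,\dots,v_k$ be an orthonormal frame. The operator $v_1\cdots v_k\gamma^\eps$ acts on the even part of $F(E)$ by one of two fixed opposite scalars, and the sign changes with the orientation of the frame. Hence our loop does not lift to a closed loop in $\Pi^{\mathrm{st}}$. This is impossible, because $S$ is simply connected and so the covering $\Pi\to S$ is trivial.
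\end{proof}

\subsection{Second Chern classes}
The example of \S\ref{fano} can also be distinguished by a characteristic class. For a Lagrangian $Y$ with $c_1(T_Y)=0$, the normal sequence gives $c_2(T_X)|_Y=2c_2(T_Y)$. For two such Lagrangians, the class
\[
a(Y,Z)=c_2(T_Y)|_W-c_2(T_Z)|_W\in H^4(W,\Z)
\]
is therefore killed by $2$.

\begin{prop}
For the Lagrangians of \S\ref{fano} one has $a(Y,Z)\neq0$.
\end{prop}

\begin{proof}
We have $T_Y|_B=T_B\oplus L_1$, $T_Z|_B=T_B\oplus L_2$ and $c_1(L_1)=c_1(L_2)$. So $a(Y,Z)=c_2(L_1)-c_2(L_2)$.

The groups $H^2(G,\Z)$ and $H^4(G,\Z)$ are infinite cyclic. They are generated by the hyperplane class $u$ and by the second Chern class $c$ of the tautological bundle, and $u^2=2c$. Use primes for the second factor of $G\times G$. Then $H^4(G\times G,\Z)$ has basis $c,\,uu',\,c'$. The $\Gm$-bundle $Q\to G\times G$ has Euler class $\pm(u-u')$. By the Gysin sequence, the kernel of $H^4(G\times G,\Z)\to H^4(Q,\Z)$ is spanned by $2c-uu'$ and $uu'-2c'$. It does not contain $c-c'$. Finally, $H^4(Q,\Z)\cong H^4(B,\Z)$ by Theorem \ref{lef}.
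\end{proof}

We expect that $a(Y,Z)$ is the Bockstein of the class $\beta_3$ of \cite{HHR}. We have not proved this, and nothing above depends on it.

\end{document}
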